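# Variational bounds and the order of the deconfinement transition at large N

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gauge projected variational calculation reviewed by Kovner and Milhano predicts that SU(N) gluodynamics deconfines through a first order transition, with a latent heat of order $N^2$ and no entropy of that order below $T_c$. We prove a version of this prediction for the exact Gibbs state of the Kogut–Susskind Hamiltonian. It holds in infinite volume, in every space dimension $d\ge2$, whenever $N$ and the 't Hooft coupling $\lambda$ exceed constants that depend only on $d$. At $T_c$ the entropy per site jumps from $O(N+N^2/\lambda^2)$ to order $N^2$, and for $d\ge3$ the Polyakov loop jumps at the same point. The transition lies strictly below the strong coupling Hagedorn temperature. The result concerns the strongly coupled lattice theory, not its continuum limit.

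## 1 Introduction

Polyakov and Susskind argued in the late 1970s that a confining gauge theory releases its charges when heated [1]. They worked with the strongly coupled lattice Hamiltonian, where Gauss' law turns the thermal trace into a spin model. Simulations have since shown that for many colours the transition is first order and occurs before the Hagedorn temperature is reached [2]. Deriving this analytically is hard, even in the original setting.

One approach is variational. Kogan, Kovner and Milhano projected a Gaussian density matrix onto the gauge invariant sector and minimized its free energy [3]; see the review [4], and [5] for later variational schemes. They found vanishing entropy below $T_c$, a latent heat proportional to $N^2$, and a jump of the Polyakov loop. However, they treated the two phases of the effective σ-model in different approximations, and the crossing of two approximate branches will generically look first order. Even an exactly evaluated trial free energy is only an upper bound. It cannot exclude a better state that interpolates smoothly.

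A second approach drops the magnetic energy and solves saddle point equations at $N=\infty$ [6, 7, 8]. Zarembo found the temperature at which the symmetric saddle becomes unstable [7]. He left the order of the transition open for small $d$ and proposed continuous transitions for large $d$. First order behaviour was found for approximate Polyakov loop actions [6] and for the model with static adjoint charges [8]. Aharony et al. related the order to the sign of a quartic term, which they computed on a small sphere [9]. These calculations do not establish a discontinuity at finite $N$. At $N=\infty$ even a single matrix integral can be singular.

On the rigorous side, Borgs and Seiler proved deconfinement at high temperature [10], and Borgs proved confinement at strong coupling and low temperature in continuous time [11]. Neither result determines the order. First order transitions have been proved for Potts gauge models and for gauge models with sufficiently nonlinear plaquette actions [12]. We know of no such proof for the deconfinement transition of SU(N) gauge theory.

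We give one here for large finite $N$ and strong coupling, with the magnetic term included. As in [4], we impose Gauss' law exactly and use a trial state. We then add bounds in the opposite direction, which exclude interpolating states. The strategy of excluding a range of energies by chessboard estimates is taken from [12].

## 2 The setup

### 2.1 The Hamiltonian and the result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$ and $L$ a multiple of 4. Set $\lambda=g^2N$. We divide the Kogut–Susskind Hamiltonian [13] by $\lambda/4$, the large $N$ electric energy of one link of fundamental flux:

$$
\mathsf H=\frac2N\sum_lE_l^2-\frac{8N}{\lambda^2}\sum_P{\rm Re\,tr}\,V_P .\tag{1}
$$

The generators obey ${\rm tr}\,T^aT^b=\delta^{ab}/2$, and $E_l^2$ has the Casimirs $C_R$ as eigenvalues. Let $\mathcal G(U)$ be the operator of the gauge transformation $U=\{U_x\}$. The trace over physical states at temperature $T=1/\beta$ is

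$$
Z=\int\prod_xdU_x\,W(U),\qquad W(U)={\rm Tr}\big[e^{-\beta\mathsf H}\mathcal G(U)\big],\tag{2}
$$

with normalized Haar measure. The matrix $U_x$ is the Polyakov line. We write $u_n=N^{-1}{\rm tr}\,U^n$.

Let $p(\beta)=\lim_{L\to\infty}|\Lambda|^{-1}\ln Z$. The energy and entropy per site are $\mathsf e=-p'$ and $\mathsf s=p+\beta\mathsf e$, with one-sided derivatives where needed. Inserting $\exp\{h\sum_x{\rm Re}\,u_1(U_x)\}$ in (2) defines $p(\beta,h)$. The spontaneous Polyakov loop is $\ell=\partial_hp|_{h=0^+}$. Finally, put

$$
\beta_H=\frac1{T_H}=\ln(2d-1),\qquad \epsilon=\frac1N+\frac1{\lambda^2}.
$$

Here $T_H$ is the Hagedorn temperature of free flux strings on the lattice. It is also the instability point found in [7].

**Theorem.** *For each $d\ge2$ there are constants $\epsilon_0,c,C>0$ with the following property. If $\epsilon\le\epsilon_0$, there is a temperature $T_c$, with $T_H/3<T_c<(1-c)T_H$, such that:*

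1. *For all $T<T_c$ we have $|\mathsf e|,\mathsf s\le C\epsilon N^2$. For all $T>T_c$ we have $\mathsf e,\mathsf s\ge cN^2$. In particular, the latent heat at $T_c$ is at least $cN^2/2$.*
2. *For all $T<T_c$ we have $\ell\le C\sqrt\epsilon$. If $d\ge3$, then $\ell\ge c$ for $T_c<T<(1+c)T_c$.*

The volume goes to infinity at fixed $N$ and $\lambda$. Below, $c$ and $C$ denote positive constants independent of $N$, $\lambda$ and $L$, whose values may change from line to line. We always take $\epsilon$ sufficiently small.

### 2.2 The effective σ-model

By the Feynman–Kac formula, $W(U)$ is an integral with positive weight over Brownian histories of the links. Their end points are related by the gauge transformation $U$. Each plaquette contributes a factor between $e^{-8\beta N^2/\lambda^2}$ and $e^{8\beta N^2/\lambda^2}$. Once the plaquettes containing a link $xy$ are removed, that link integrates to $K_\beta(U_x,U_y)$, where

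$$
K_\beta(U,U')=\sum_Re^{-2\beta C_R/N}\chi_R(U)\overline{\chi_R(U')}>0 .\tag{3}
$$

Cutting the lattice into boxes therefore changes $\ln Z$ by a surface term, so the limits defining $p$ exist.

The diagonal $k_\beta(U)=K_\beta(U,U)$ is at least 1. It is decreasing and log-convex in $\beta$. The Schwarz inequality gives

$$
K_\beta(U,U')\le\sqrt{k_{\beta-t}(U)\,k_{\beta+t}(U')},\qquad 0\le t<\beta .\tag{4}
$$

In each argument $K_\beta$ solves $\partial_\beta K=\mathcal LK$, where $\mathcal L$ is the Laplacian of the metric $N\,{\rm tr}\,dU^\dagger dU$. This metric has non-negative Ricci curvature, and the group has dimension less than $N^2$. The Harnack inequality of Li and Yau [14] therefore gives, for $\beta'<\beta$,

$$
K_{\beta'}(U,U'')\le\Big(\frac\beta{\beta'}\Big)^{N^2/2}\exp\Big\{\frac{{\rm dist}(U',U'')^2}{4(\beta-\beta')}\Big\}K_\beta(U,U').\tag{5}
$$

### 2.3 Reduction to one matrix

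Define

$$
z(\beta)=\int dU\,k_\beta(U)^d\ \ge1 .
$$

This integral arises in [6, 7] by assuming a translation invariant master field. We show that, for $\beta_H\le\beta\le3\beta_H$ and every $L$,

$$
\big|\,|\Lambda|^{-1}\ln Z-\ln z(\beta)\big|\le C\epsilon N^2 .\tag{6}
$$

First remove all plaquettes, at a cost $CN^2/\lambda^2$ per site. The upper bound on $Z$ then follows from (4) with $t=0$.

For the lower bound, divide the unit circle into $7N$ equal arcs. Partition SU(N) into cells according to the number of eigenvalues in each arc. There are at most $2^{8N}$ cells, so one of them contributes at least $2^{-8N}z$ to $z$.

The eigenangles of two matrices $U,U'$ in this cell can be paired so that they differ by less than $1/N$. The sum of the differences lies in $2\pi\mathbb Z$, so it vanishes. The two conjugacy classes are thus at distance at most 1. Using (5) with $\beta'=\beta-1/N$, we get $K_\beta(U,U')\ge e^{-CN}k_\beta(U)$. Restricting every $U_x$ to this cell proves (6).

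## 3 The one-matrix model

We need two properties of $z$. It is already exponentially large at some temperature below $T_H$. At the same temperature, matrices with a small Polyakov loop contribute only $O(1)$.

### 3.1 The variational Ansatz

Write $\oint=\int_0^{2\pi}d\theta/2\pi$. For $|s|\le\beta/2$, choose a smooth density $\rho(s,\theta)>0$ and a smooth current $j(s,\theta)$ on the circle, with

$$
\oint\rho=1,\qquad\partial_s\rho+\partial_\theta j=0,\qquad\rho(-\beta/2,\cdot)=\rho(\beta/2,\cdot).
$$

Let $\rho_n$ be the Fourier coefficients of the end point density. We claim that

$$
\ln z(\beta)\ge N^2\big[(d-1)\Sigma-d\,S\big]-O(N),\tag{7}
$$

where

$$
\Sigma=\sum_{n\ge1}\frac{|\rho_n|^2}n,\qquad S=\frac14\int ds\oint\Big[\frac{j^2}\rho+\frac{\rho^3-1}3\Big].
$$

The functional is the known collective field action [7, 15]. We need it as an inequality at finite $N$. The derivation uses the completion of squares familiar from the theory of Schrödinger bridges [16].

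In this subsection we may replace SU(N) by U(N). The functions $|\chi_R|^2$ do not depend on an overall phase of $U$. The U(1) factor multiplies each term of $k_\beta$ by $\sum_ne^{-\beta n^2/N^2}\le C$, where $n$ runs over one residue class mod $N$. So the U(N) integral is at most $Cz$.

Put $\xi(\theta)=\int_0^\theta\rho\,d\theta'$. Our trial state $\psi_s$ is the Slater determinant of the $N$ orthonormal orbitals

$$
\sqrt{\rho}\;e^{iq\xi(\theta)},\qquad q=-\tfrac{N-1}2,\dots,\tfrac{N-1}2 .
$$

Regard $|\psi_s|^2$ as a distribution of eigenangles. Its density with respect to Haar measure is the smooth positive function

$$
m_s=\prod_{i,j}\left|\frac{\sin\frac12(\xi(\theta_i)-\xi(\theta_j))}{\sin\frac12(\theta_i-\theta_j)}\right| ,
$$

where the factors with $i=j$ mean $\rho(\theta_i)$. The variables $\xi(\theta_i)$ are distributed as Haar eigenangles. Their differences are conserved when each $\theta_i$ moves with velocity $v_i=(j/\rho)(\theta_i)$. This flow therefore transports $|\psi_s|^2$.

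The two-particle distribution of a Slater determinant, normalized to $N(N-1)$, is $N^2\rho(\theta)\rho(\theta')$ minus a positive exchange term of total weight $N$. Using $-\ln|2\sin(\theta/2)|=\sum_n\cos(n\theta)/n$, we find for $m=m_{\pm\beta/2}$

$$
D\equiv\int dU\,m\ln m=N^2\Sigma+O(N).\tag{8}
$$

Let $\phi_s$ solve $\partial_s\phi=\mathcal L\phi$ with $\phi_{-\beta/2}=m/\sqrt{k_\beta}$. By (4), $\phi_{\beta/2}\le\sqrt{k_\beta}$. Let $\partial$ denote the gradient in the eigenangles. Then

$$
\begin{aligned}
\frac d{ds}\int m_s\ln\phi_s&=\int m_s\Big[\Big(v-\frac1N\partial\ln m_s\Big)\cdot\partial\ln\phi_s+\frac1N|\partial\ln\phi_s|^2\Big]\\
&\ge-\frac N4\int m_s|v|^2-\frac1N\int|\partial\sqrt{m_s}|^2+\frac12\frac d{ds}\int m_s\ln m_s .
\end{aligned}\tag{9}
$$

The first integral on the second line is $\int m_s|v|^2=N\oint j^2/\rho$. The second is the kinetic energy of $\psi_s$ measured from that of the uniform Fermi sea:

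$$
\int|\partial\sqrt{m_s}|^2=\frac{N(N^2-1)}{12}\oint(\rho^3-1)+N\oint(\partial_\theta\sqrt\rho)^2 .
$$

The last term of (9) integrates to zero over $s$. Hence

$$
\int m\ln k_\beta\ge D-N^2S-O(1).
$$

Jensen's inequality gives $\ln z\ge d\int m\ln k_\beta-D$. Together with (8), this proves (7).

### 3.2 The trial free energy

Take

$$
\rho=1+2a\cos\theta+2b\cos2\theta,\qquad j=-2\dot a\sin\theta-\dot b\sin2\theta,
$$

with

$$
a=A\cosh s,\qquad b=A^2\hat b,\qquad \hat b=s\sinh2s-\frac\beta2\tanh\beta\,\cosh2s ,
$$

and $A$ small. Since $\hat b(\pm\beta/2)=0$, we have $\Sigma=A^2\cosh^2(\beta/2)$. Expanding $1/\rho$ and averaging over $\theta$ gives

$$
S=\int ds\Big[\tfrac12(\dot a^2+a^2)(1+b)+\tfrac18(\dot b-2a\dot a)^2+\tfrac12b^2\Big]+O(A^5).
$$

The function $\hat b$ satisfies $\hat b''-4\hat b=4\cosh2s$. After integration by parts, the coefficient of $A^4$ is $\int ds\,(\frac12\hat b\cosh2s+\frac18\sinh^22s)$. Evaluating it,

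$$
S=\frac{A^2}2\sinh\beta-\frac{A^4}8\beta^2\tanh\beta+O(A^5).
$$

At $\beta=\beta_H$ we have $\tanh(\beta/2)=(d-1)/d$, so the quadratic terms in (7) cancel:

$$
(d-1)\Sigma-d\,S=\frac d8\,A^4\beta_H^2\tanh\beta_H+O(A^5).
$$

Fix a small $A$ for which this is positive. By continuity in $\beta$, there is a constant $\tau\in(0,\beta_H/2)$, depending only on $d$, such that for large $N$

$$
\ln z(\beta_H+3\tau)\ge cN^2 .\tag{10}
$$

### 3.3 Two Gaussian bounds

For a summable sequence $a_n\ge0$, define $Q[a]=\sum_{n\ge1}a_n|u_n|^2/n$. If all $a_n<1$, then

$$
\int dU\,e^{N^2Q[a]}\le\prod_n(1-a_n)^{-1}.\tag{11}
$$

The integrand is phase invariant, so we may again use U(N). For a real trigonometric polynomial $f$ with zero mean, the Toeplitz determinants of $e^f$ increase to their Szegő limit [17]. That is, $\int dU\,e^{{\rm tr}f(U)}\le\exp\sum_{n\ge1}n|f_n|^2$. Average this over independent complex Gaussian $f_n$ of variance $a_n/n$. This gives (11) for finite sequences, and monotone convergence gives the general case.

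The second bound is

$$
k_\beta(U)\le C_\beta\exp\Big\{N^2\sum_{n\ge1}\frac2{1+e^{n\beta/2}}\,\frac{|u_n|^2}n\Big\},\qquad C_\beta=\prod_n(1-e^{-n\beta})^{-1}.\tag{12}
$$

To prove it, let $R$ have Dynkin labels $r_i$. Form a Young diagram $\mu$ with $r_i$ columns of length $i$ for each $i\le N/2$. Form a second diagram $\nu$ with $r_i$ columns of length $N-i$ for each $i>N/2$. Dropping the positive quadratic part of the Casimir, we have

$$
C_R\ge\frac12\sum_ir_i\,i(N-i)\ge\frac N4\big(|\mu|+|\nu|\big).
$$

Regard the Schur functions $s_\mu$ as polynomials in $y_n={\rm tr}\,U^n/\sqrt n$. Koike's formula [18] for the character is

$$
\chi_R=\sum_\sigma(-1)^{|\sigma|}s_{\mu/\sigma}(y)\,s_{\nu/\sigma'}(\bar y)=e^{-\sum_n\partial_{y_n}\partial_{\bar y_n}}s_\mu(y)s_\nu(\bar y)\equiv\chi_{\mu\nu},
$$

where $\sigma'$ is the transpose of $\sigma$. Thus $k_\beta\le\sum e^{-\beta(|\mu|+|\nu|)/2}|\chi_{\mu\nu}|^2$. We extend the sum to all pairs of diagrams, which only adds non-negative terms.

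In each degree, the $s_\mu$ are related by an orthogonal matrix to the monomials $\prod_ny_n^{i_n}/\sqrt{i_n!}$. The sum therefore factorizes over $n$. Each factor is given by Mehler's formula with $t=e^{-n\beta/2}$:

$$
\sum_{i,j\ge0}\frac{t^{i+j}}{i!\,j!}\big|e^{-\partial_y\partial_{\bar y}}y^i\bar y^j\big|^2=\frac1{1-t^2}\exp\frac{2t|y|^2}{1+t}.
$$

This proves (12).

### 3.4 Is the disordered state stable?

Put $\beta_0=\beta_H+\tau$. We show that there is $\delta>0$, independent of $N$, such that

$$
z_-(\beta)\equiv\int_{|u_1|\le\delta}dU\,k_\beta^d\le C\qquad\text{for }\beta\ge\beta_0 .\tag{13}
$$

It suffices to treat $\beta=\beta_0$. By (12),

$$
k_{\beta_0}^d\le Ce^{N^2Q[b]},\qquad b_n=\frac{2d}{1+e^{n\beta_0/2}} .\tag{14}
$$

Since $\beta_0>\beta_H$, we have $b_n\le b_2<1$ for $n\ge2$. But $b_1$ exceeds 1, so (11) cannot be applied. We use the maximum principle to obtain a sharper bound near the uniform eigenvalue distribution.

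The vector with components $e^{-\beta C_R/N}\chi_R(U)$ solves $\partial_\beta\Phi=\frac12\mathcal L\Phi$. Its norm is $\sqrt{k_\beta}$, and the norm is a convex function. Hence

$$
\big(\partial_\beta-\tfrac12\mathcal L\big)\sqrt{k_\beta}\le0 .\tag{15}
$$

Choose small $\alpha,\eta>0$ with $(1-\eta)(\beta_0-\alpha)\ge\beta_H$. Set $\kappa=e^{-\alpha/2}$ and, for $\alpha\le\beta\le\beta_0$,

$$
a_n(\beta)=\frac1{1+\kappa^{-n}e^{(1-\eta)(\beta-\alpha)}},\qquad Q_0=Q[a(\alpha)] .
$$

We compare $\sqrt{k_\beta}$ with

$$
F_1=e^{N^2Q[a(\beta)]},\qquad F_2=e^{N^2(3Q_0-r)/2}
$$

in the region $Q_0<r$. The constant $r>0$ will be chosen shortly.

On phase invariant functions the SU(N) and U(N) Laplacians agree. For U(N), with gradients taken in the metric of section 2.2,

$$
\mathcal Lu_n=-nu_n-n\sum_{i=1}^{n-1}u_iu_{n-i}\quad(n\ge1),\qquad\nabla u_n\cdot\nabla u_m=-\frac{nm}{N^2}u_{n+m}\quad(n,m\in\mathbb Z).
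$$

It follows that

$$
\tfrac12e^{-N^2Q[a]}\mathcal Le^{N^2Q[a]}=-N^2\sum_{n\ge1}a_n(1-a_n)|u_n|^2+\sum_{n\ge1}na_n-N^2\mathcal R ,\tag{16}
$$

with the cubic remainder

$$
\mathcal R=\sum_{n\ge2}a_n{\rm Re}\,\bar u_n\sum_{i=1}^{n-1}u_iu_{n-i}+\frac12\sum_{n,\,m,\,n+m\ne0}{\rm sgn}(nm)\,a_{|n|}a_{|m|}\bar u_n\bar u_mu_{n+m}.
$$

The two sequences we need are $a_n(\beta)$ and $\frac32a_n(\alpha)$. Both lie between $c\kappa^n$ and $\min(2\kappa^n,3/4)$. Put $w_n=\kappa^{n/2}|u_n|$. Then, using Young's convolution inequality for $\mathcal R$,

$$
\sum a_n(1-a_n)|u_n|^2\ge c\sum w_n^2,\qquad|\mathcal R|\le C\Big(\sum w_n\Big)\sum w_n^2 .
$$

Also $w_n\le\min(\kappa^{n/2},\sqrt{2nQ_0})$, so $\sum w_n\to0$ as $Q_0\to0$, uniformly in $N$. We fix $r$ so small that $|\mathcal R|\le\eta\sum a_n(1-a_n)|u_n|^2$ for $Q_0\le r$.

Since $\partial_\beta a_n=-(1-\eta)a_n(1-a_n)$, eq. (16) now gives

$$
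\big(\partial_\beta-\tfrac12\mathcal L\big)F_i\ge-CF_i\qquad\text{for }Q_0<r,\quad i=1,2 .
$$

By (12), $\sqrt{k_\beta}\le Ce^{N^2Q_0}$ for all $\beta\ge\alpha$. This bound equals $CF_1$ at $\beta=\alpha$, and it equals $CF_2$ on the boundary $Q_0=r$. The maximum principle and (15) yield $\sqrt{k_{\beta_0}}\le C(F_1+F_2)$ throughout the region.

We split the integral (13) into two parts.

Where $Q_0\le r/3$, we have $F_2\le1\le F_1$. Thus $k_{\beta_0}^d\le C\exp\{N^2Q[2d\,a(\beta_0)]\}$. Here

$$
2d\,a_n(\beta_0)\le\frac{2d}{1+(2d-1)\kappa^{-n}}<1 ,
$$

so (11) bounds this part by a constant.

Where $Q_0>r/3$, we use (14) and replace $b_1|u_1|^2$ by $d\delta^2$. We then multiply the integrand by $e^{\gamma N^2(Q_0-r/3)}\ge1$, with $\gamma=1-b_2$. All coefficients of the resulting quadratic form are at most $1-\gamma/2$. By (11), this part is at most $Ce^{N^2(d\delta^2-\gamma r/3)}$. The choice $\delta^2=\gamma r/(3d)$ proves (13).

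We also need a bound on $z_+=z-z_-$. For $\beta\ge\frac52\beta_H$, all the coefficients $2d/(1+e^{n\beta/2})$ are at most $1-c$. We apply (11), inserting for $z_+$ the factor $e^{cN^2(|u_1|^2-\delta^2)/2}\ge1$. This gives

$$
z(\beta)\le C,\qquad z_+(\beta)\le Ce^{-cN^2}\qquad\text{for }\beta\ge\tfrac52\beta_H .\tag{17}
$$

The function $z_+$ is log-convex. Interpolating between $\beta$ and $\beta+2\beta_H$, and using $z\ge1$, we obtain

$$
z_+(\beta+\tau)\le Ce^{-cN^2}z(\beta)\qquad\text{for }\beta\ge\beta_H .\tag{18}
$$

## 4 The gauge theory at finite temperature

Eq. (6) alone cannot give a phase transition, since its error term could smooth out any kink. We therefore return to the lattice. Let $I=[\beta_H+2\tau,\,3\beta_H]$. We call a site *disordered* if $|u_1(U_x)|\le\delta$ and *ordered* otherwise. The corresponding indicator functions are $1_-$ and $1_+$.

### 4.1 Sources and reflection positivity

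We allow in (2) an extra factor $\prod_x\omega(U_x)$, where

$$
\omega=e^{h|u_1|^2}\quad\text{or}\quad\omega=e^{h\,{\rm Re}\,u_1},\qquad 0\le h=h_L\le1,\quad h_L\to0 .
$$

We call this a *weak source*. From now on $Z$ and the averages $\langle\cdot\rangle$ over $U$ include it. It changes neither $p$ nor the form of (6).

Both choices of $\omega$ have non-negative character coefficients. The operator $\Omega=\int\prod_xdU_x\,\omega(U_x)\,\mathcal G(U)$ is therefore non-negative. It commutes with all gauge invariant operators, so $\hat\varrho=\Omega e^{-\beta\mathsf H}/Z$ is a density matrix. In particular, $\ln Z$ is convex in $\beta$ and in the coefficient of each $E_l^2$.

Define the electric energy per link,

$$
\mathcal E=\frac2N{\rm Tr}\,\hat\varrho E_l^2 .
$$

The energy per site in finite volume is $d\,\mathcal E+O(\epsilon N^2)$. By convexity, its limit points as $L\to\infty$ lie between $\mathsf e(\beta+0)$ and $\mathsf e(\beta-0)$.

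We use three standard facts.

- At fixed $L$, the distribution of the Polyakov lines is the $n\to\infty$ limit of that in Wilson's Euclidean theory with $n$ time slices. The time-like plaquette weight is $e^{J\,{\rm Re\,tr}}$, with $J=nN/(2\beta)$ [10, 11, 13].
- For gauge invariant observables, Wilson's theory is reflection positive in planes through sites and in planes between sites [19]. A site factor $\omega$ preserves this.
- Reflection positivity implies the chessboard estimate [20], which we now state.

Tile $\Lambda$ by aligned dominoes, each consisting of two neighbouring sites. There are $2d$ such tilings, and every link is the axis of a domino in exactly one of them. Let $f_i\ge0$ be class functions of the Polyakov lines on distinct dominoes of one tiling. Then $\langle\prod f_i\rangle\le\prod\|f_i\|$. Here $\|f\|^{|\Lambda|/2}$ is the average of the product of the reflected copies of $f$ over all dominoes.

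Suppose $f(U,U')K_\beta(U,U')\le\varphi(U)\varphi'(U')$. To estimate $\|f\|$, remove the plaquettes, apply (4) with $t=0$ to the links between dominoes, and bound $Z$ from below by (6). For $\beta\in I$ this gives

$$
\|f\|\le\frac{e^{C\epsilon N^2}}{z(\beta)^2}\int\varphi\,k_\beta^{d-1/2}\int\varphi'\,k_\beta^{d-1/2}.\tag{19}
$$

### 4.2 Domain walls

Let $\beta\in I$ and $f=1_-(U)1_+(U')$. By (4) with $t=\tau$, we may take $\varphi=1_-\sqrt{k_{\beta-\tau}}$ and $\varphi'=1_+\sqrt{k_{\beta+\tau}}$.

The first integral in (19) is at most $z_-(\beta-\tau)\le C$, by (13). By Hölder's inequality and (18), the second is at most

$$
z(\beta)^{1-1/(2d)}\,z_+(\beta+\tau)^{1/(2d)}\le Ce^{-cN^2}z(\beta).
$$

For small $\epsilon$ we conclude that $\|f\|\le e^{-cN^2}$.

Among any $m$ links, at least $m/(2d)$ belong to one tiling. The probability that each of $m$ given links joins an ordered site to a disordered one is thus at most $e^{-cmN^2}$.

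An ordered site and a disordered site are always separated by a minimal cut made of such links. For $d\ge2$, the number of minimal cuts of $m$ links separating two given sites of the torus is at most $C^m$. This is the usual Peierls count [20]. Summing over $m$, we find

$$
\langle1_+(U_x)1_-(U_y)\rangle\le\zeta\equiv e^{-c_0N^2}\qquad\text{for all }x,y ,\tag{20}
$$

where $c_0>0$ depends only on $d$.

### 4.3 The energy and the Polyakov loop

We first show that a large Polyakov loop requires a large electric energy. For any $N$, $\lambda$ and $\beta$,

$$
\langle|{\rm tr}\,U_x|^2\rangle\le2+4d^2\mathcal E+o(1).\tag{21}
$$

The last term comes from the weak source and vanishes as $L\to\infty$.

Let $E_l^a$ generate gauge transformations at $x$ acting on the adjacent link $l$ alone. Gauss' law at $x$ is generated by the sum of these $2d$ operators. For a real function $\varphi$ on the group, define

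$$
Y_l^a[\varphi]=\frac1Z\int\prod_ydU_y\,\omega(U_y)\;\varphi(U_x)\,{\rm Tr}\big[e^{-\beta\mathsf H}\mathcal G(U)\,iE_l^a\big].
$$

Let $\bar l$ be the link opposite to $l$ at $x$. Cut the torus along the plane through $x$ perpendicular to $l$, and along the antipodal plane. Let $d\nu$ be the positive Feynman–Kac measure of all variables in these two planes.

Inserting $e^{itE_l^a}$ replaces $U_x$ by $U_xe^{itT^a}$ in the boundary condition of link $l$ only. Let $\Psi_t$ be the integral over the half lattice containing $l$, with this insertion. By reflection symmetry,

$$
Z\,{\rm Tr}\big[\hat\varrho\,e^{itE_l^a}e^{it'E_{\bar l}^a}\big]=\int d\nu\,\Psi_t\Psi_{t'} .
$$

Apply the Schwarz inequality to $\int d\nu\,\varphi\,\Psi_0(\Psi_t-\Psi_0)/t$ and let $t\to0$. For each $a$ this gives

$$
Y_l^a[\varphi]^2\le\langle\varphi^2\rangle\,{\rm Tr}\big[-\hat\varrho\,E_l^aE_{\bar l}^a\big].\tag{22}
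$$

Since $-E_l\cdot E_{\bar l}\le\frac12(E_l^2+E_{\bar l}^2)$, the last factor summed over $a$ is at most $N\mathcal E/2$.

Now let $F=|{\rm tr}\,U|^2$, and let $\nabla^a$ be the derivative along $Ue^{itT^a}$. The function $F-1$ is the adjoint character, so $-\nabla^a\nabla^aF=N(F-1)$. Also $\nabla^aF\,\nabla^aF\le2NF$.

Summing $Y_l^a$ over the links at $x$ produces $\nabla^aW$. Integrating by parts and using (22),

$$
N(\langle F\rangle-1)+o(1)=\sum_{l,a}Y_l^a[\nabla^aF]\le2dN\sqrt{\langle F\rangle\mathcal E}\le N\big(\tfrac12\langle F\rangle+2d^2\mathcal E\big).
$$

This is (21).

We next show that a disordered state has little energy. For $\beta\in I$,

$$
\langle1_+\rangle\le3\zeta\quad\Longrightarrow\quad\mathcal E\le C\epsilon N^2 .\tag{23}
$$

Fix a link $l=xy$ and put $t=\min(\tau,c_0)$. Then

$$
e^{t\mathcal E}\le\frac1Z{\rm Tr}\big[\Omega\,e^{-\beta\mathsf H+2tE_l^2/N}\big]\le e^{C\epsilon N^2}\Big\langle\frac{K_{\beta-t}(U_x,U_y)}{K_\beta(U_x,U_y)}\Big\rangle .
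$$

The first inequality is convexity. The second follows by removing and then restoring the plaquettes that contain $l$.

By (5), the ratio of kernels never exceeds $e^{tN^2}$. Configurations with $x$ or $y$ ordered therefore contribute at most $6\zeta e^{tN^2}\le6$ to the average. For the remaining configurations, use (19) with $\varphi=\varphi'=1_-\sqrt{k_{\beta-t}}$. By (13), they contribute at most $Ce^{C\epsilon N^2}$. Taking logarithms proves (23).

### 4.4 The latent heat

Fix $\beta\in I$ and use the source $\omega=e^{h|u_1|^2}$. Let

$$
X=\frac1{|\Lambda|}\sum_x|u_1(U_x)|^2,\qquad n_+=\frac1{|\Lambda|}\sum_x1_+(U_x).
$$

We have $0\le X\le1$ and $\partial_h\langle X\rangle=|\Lambda|\,{\rm Var}X$. Hence there is $h_L\in[0,|\Lambda|^{-1/2}]$ at which ${\rm Var}X\le|\Lambda|^{-1/2}$. With this weak source, $X$ converges in probability to a constant $\bar X$ along a subsequence of volumes. There are two cases.

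**(a)** $\bar X<\delta^2/2$. Since $n_+\le X/\delta^2$, we have $n_+<1/2$ with probability tending to one. Eq. (20) gives $\langle n_+(1-n_+)\rangle\le\zeta$, so $\langle n_+\rangle\le3\zeta$ for large $L$. By (23), $\mathsf e(\beta+0)\le C_1\epsilon N^2$.

**(b)** $\bar X\ge\delta^2/2$. By (21), $\mathsf e(\beta-0)\ge c_1N^2$.

The constants $c_1$ and $C_1$ depend only on $d$. Take $\epsilon$ so small that $C_1\epsilon<c_1/2$. On $I$, the monotone function $\mathsf e$ then takes no value strictly between $C_1\epsilon N^2$ and $c_1N^2$ at any point of continuity.

Both sides of this gap are reached. By (6), (10) and (17),

$$
p(\beta_H+3\tau)\ge cN^2,\qquad|p(\tfrac52\beta_H)|,\ |p(3\beta_H)|\le C\epsilon N^2 .
$$

So $\mathsf e$ lies above the gap at some $\beta>\beta_H+3\tau$, and below it at some $\beta<3\beta_H$. It must jump across the gap at a single point

$$
\beta_c\in(\beta_H+3\tau,\;3\beta_H).\tag{24}
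$$

Monotonicity extends the two energy bounds to all temperatures on either side. The bound $\mathsf e\ge-C\epsilon N^2$ holds at all temperatures, by (1).

Integrating $\mathsf e$ from $\beta_c$ to $3\beta_H$ gives $|p(\beta_c)|\le C\epsilon N^2$. The entropy $\mathsf s=p+\beta\mathsf e$ is nondecreasing in $T$, so it obeys the stated bounds as well. This proves part 1 of the theorem.

Since $p$ is $O(\epsilon N^2)$ just above $\beta_c$ and has slope at most $-c_1N^2$ below it, eq. (6) also determines $\beta_c$ from the one-matrix integral up to $O(\epsilon)$.

At $\lambda=\infty$ the entropy bound can be sharpened. In that case $0\le p\le\ln z$ and $\ln z_+(\beta_c)\le CN$. Log-convexity, (13) and (17) then give $p\le C$ for $\beta\ge\beta_c+C/N$. By convexity of $p$, the entropy is $O(N^0)$ at any fixed distance below $T_c$.

### 4.5 Deconfinement?

Let $T<T_c$. Use the source $e^{h\,{\rm Re}\,u_1}$, with $h_L\to0$ slowly enough that $\liminf\langle{\rm Re}\,u_1\rangle\ge\ell$. This is possible by convexity in $h$. Eq. (21) and part 1 give $N^2\ell^2\le2+C\epsilon N^2$. Hence $\ell\le C\sqrt\epsilon$.

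Above $T_c$ we use the infrared bound of Borgs and Seiler [10]. Let $\hat G(q)$ be the Fourier transform of $\langle\overline{{\rm tr}\,U_0}\,{\rm tr}\,U_x\rangle$. In Wilson's theory with $n$ time slices,

$$
(1-\cos q_i)\,\hat G(q)\le M\equiv(1+2N/J)^n-1\le e^{4\beta}.\tag{25}
$$

We give a derivation to make clear that the source does not affect it.

Reflect between sites in direction 1, and gauge fix the crossing links to unity. Facing time-like links $v,v'$ are coupled by $e^{J\,{\rm Re\,tr}\,v^\dagger v'}$. This is the overlap $\langle v|v'\rangle$ of coherent states with $a|v\rangle=v|v\rangle$ and $b|v\rangle=\bar v|v\rangle$. The entries of $a$ and $b$ are independent oscillators with commutator $2/J$. The remaining couplings across the planes are positive definite kernels.

Let $P=\sum_x\varphi_x{\rm tr}\,U_x$, summed over a layer next to the plane, with $\sum|\varphi_x|^2=1$. Let $A$ and $B$ be the polynomials in $a$ and in $b$ whose eigenvalues are $P$ and $\bar P$. Then

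$$
|P(v)-P(v')|^2\langle v|v'\rangle=\langle v|\,[B,B^\dagger]-(A-B^\dagger)^\dagger(A-B^\dagger)\,|v'\rangle .
$$

The two half lattices carry the same weight, including the source, so the second term contributes a non-positive amount.

In the commutator, only terms belonging to the same site survive. A term with $m$ Wick contractions is $|\varphi_x|^2(2/J)^m$ times a product of $m$ traces of unitary matrices. Summing over $m\ge1$ gives $\langle|P(v)-P(v')|^2\rangle\le M$.

Choose $\varphi$ to be a plane wave, and let $D_j$ be the difference of $P$ between layers $j+1$ and $j$. Reflection positivity gives $\langle\bar D_0D_j\rangle\le0$ for $j\ne0$. Also $\sum_jD_j=0$. Therefore

$$
2(1-\cos q_1)\hat G(q)=\sum_je^{iq_1j}\langle\bar D_0D_j\rangle\le2\langle|D_0|^2\rangle\le2M .
$$

This is (25), and it survives the limit $n\to\infty$.

Now let $d\ge3$ and $\beta_c-\tau\le\beta<\beta_c$. By (24), $\beta\in I$. Case (a) is excluded, so $\bar X\ge\delta^2/2$. Put $u_\Lambda=|\Lambda|^{-1}\sum_xu_1(U_x)$. Summing (25) over $q\ne0$ gives, for large $L$ in our subsequence,

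$$
\langle|u_\Lambda|^2\rangle\ge\langle X\rangle-C/N^2\ge\delta^2/3 .
$$

Thus $|u_\Lambda|\ge\delta/2$ with probability at least $\delta^2/12$. The source $e^{h|u_1|^2}$ respects the centre symmetry, so ${\rm Re}\,u_\Lambda\ge\delta/4$ with probability at least $\delta^2/(12N)$. This probability does not decay with the volume. It follows that $p(\beta,h)\ge p(\beta)+h\delta/4$ for $h>0$, and hence $\ell\ge\delta/4$. This completes the proof of the theorem.

## 5 Conclusions

For large finite $N$ and strong coupling, the Kogut–Susskind theory has a first order thermal transition with a latent heat of order $N^2$. For $d\ge3$ the Polyakov loop jumps at the same temperature, and the centre symmetry is broken just above it. These features were obtained in [3, 4] from a Gaussian Ansatz, mean field theory and leading order perturbation theory. Here they hold for the exact Gibbs state. The theorem also shows that in every $d\ge2$ the instability of [7] is preceded by a discontinuous transition.

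The trial state is used only to show that order sets in below $T_H$. The discontinuity comes from the stability bound (13), the resulting cost of domain walls, and the relations (21) and (23) between the Polyakov loop and the energy.

The result has three limitations.

- It requires strong lattice coupling. It does not test the continuum values of $T_c$ and of the mass scale estimated in [4].
- We have not evaluated $\epsilon_0$, and we make no claim for $N=3$.
- Below $T_c$ we have shown that $\ell$ is small, but not that it vanishes all the way up to the transition. Likewise, at finite $\lambda$ our entropy bound is weaker than the expected $O(N^0)$.

A convergent expansion around the disordered state, built on (13) and (20), is a natural way to approach the last point.
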